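\documentclass[twoside]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{conj}{Conjecture}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\slc}[1]{\langle #1\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Minkowski sums in dimension three]{Volume of the Minkowski sums of compact sets in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A[k]$ be the $k$-fold Minkowski sum of a compact set $A\subset\R^d$ with itself. A conjecture of Bobkov, Madiman and Wang (2011) asserts that the volume of $\frac1kA[k]$ never decreases as $k$ grows. It is true for $d=1$ and false for $d\ge12$, and Fradelizi, L\'angi and Zvavitch proved it for star-shaped sets when $d=2,3$. We prove the conjecture for all compact sets in $\R^3$ and all $k$, and we determine the cases of equality. The proof expresses the volumes as dimensions of spaces of Laurent polynomials, and studies these spaces on generic linear sections of a toric threefold in large positive characteristic.
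\end{abstract}

\maketitle

\section{Introduction}

For $A,B\subset\R^d$ let $A+B=\{a+b:a\in A,\ b\in B\}$ be their Minkowski sum, and write $A[k]=A+\dots+A$ for the sum with $k$ terms. If $A$ is compact, then the averages $\frac1kA[k]$ lie in the convex hull $\conv A$ and converge to it in Hausdorff distance. This is due to Shapley, Folkman and Starr \cite{St} and to Emerson and Greenleaf \cite{EG}; see \cite{FMMZ2} for a survey. Consecutive averages need not be nested. Still, by analogy with the monotonicity of entropy in the central limit theorem \cite{ABBN}, Bobkov, Madiman and Wang \cite{BMW} proposed that their volumes are monotone.

\begin{conj}[Bobkov--Madiman--Wang]\label{conj}
Every compact set $A\subset\R^d$ satisfies, for all $k\ge1$,
\begin{equation}\label{eq:BMW}
\vol\left(\frac1kA[k]\right)\le\vol\left(\frac1{k+1}A[k+1]\right).
\end{equation}
\end{conj}

The case $k=1$ is trivial. Fradelizi, Madiman, Marsiglietti and Zvavitch \cite{FMMZ1,FMMZ2} proved Conjecture~\ref{conj} on the line and disproved it for $d\ge12$. Fradelizi, L\'angi and Zvavitch \cite{FLZ} proved \eqref{eq:BMW} for star-shaped sets when $k\ge(d-1)(d-2)$, which covers all $k$ if $d\le 3$, and for certain planar convex bodies with holes. For general compact sets the range $2\le d\le11$ is recorded as open in the recent paper \cite{FMMSZ}.

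Our aim is to settle the three-dimensional case, with no assumption on the set or on the number of summands.

\begin{thm}\label{thm:main}
Let $A\subset\R^3$ be a nonempty compact set and let $k\ge2$. Then
\[
\vol\left(\frac1kA[k]\right)\le\vol\left(\frac1{k+1}A[k+1]\right).
\]
Equality holds if and only if $\vol(A[k+1])=0$ or $\frac1kA[k]=\conv A$.
\end{thm}

Taking products with a segment, we obtain the same statement in lower dimensions. Thus Conjecture~\ref{conj} is true for $d\le3$.

The proof in \cite{FLZ} uses the segments joining the center of $A$ to its other points, whose sums already fill a definite part of $k\conv A$. A general compact set may be totally disconnected, and $A[k]$ may be the first of its sums to have positive volume, so a different method is needed.

We discretize $A$ and replace it by the span $L$ of the corresponding monomials, so that $\vol(A[k])$ becomes $\dim L^k$. Three generic elements of $L$ cut out a surface, a curve and a finite set of points. We reduce \eqref{eq:BMW} to a linear inequality between the dimensions of certain spaces $R_1,\dots,R_{k+1}$ of functions on the curve. This inequality is threatened when the first few of these spaces are large. In that case we find functions of degree one which behave like additional points of $A$: they multiply $L^k$ into $L^{k+1}$, exactly or up to a controlled error. Lower bounds for products of subspaces then make $L^{k+1}$ large enough.

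The use of Hilbert functions for iterated sumsets goes back to Khovanski\u{\i} \cite{Kh}; see also Eliahou and Mazumdar \cite{EM}, and Elias \cite{El}, who uses generic hyperplane sections for sets of integers. Cutting down to points in uniform position is the method of Castelnuovo, as developed by Harris (see \cite[Chapter III]{ACGH}). The sources of the other ingredients are given where they appear.

Section~\ref{sec:tools} contains the algebraic tools, and Section~\ref{sec:proof} the proof of Theorem~\ref{thm:main}. In Section~\ref{sec:remarks} we record a uniform version of the strict inequality and comment on the dimensions $4\le d\le11$, which remain open.

\section{Products of subspaces and generic sections}\label{sec:tools}

All algebras are commutative and all subspaces are finite dimensional. For subspaces $X,Y$ of an algebra, $XY$ is the span of the products $xy$ with $x\in X$, $y\in Y$, and $X^m$ is the $m$-fold product, with $X^0$ the ground field. We put
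\[
\dim(X\mid Y)=\dim(X+Y)-\dim Y,
\]
so that $\dim(X\mid Z)\le\dim(X\mid Y)+\dim(Y\mid Z)$. We write $\N$ for the set of non-negative integers, $o$ for the origin, and $e_1,e_2,e_3$ for the standard basis of $\R^3$.

The first lemma is a linear form of Pl\"unnecke's method for restricted addition graphs (see \cite{Ru}). The middle step of its proof is the argument of Petridis \cite{Pe}, which was adapted to subspaces by Lecouvey \cite{Le}.

\begin{lem}\label{lem:chain}
Let $m\ge0$, and let $L,Z_1,\dots,Z_{m+1}$ be subspaces of an algebra. Then there is a subspace $B\subseteq Z_1$ such that
\[
\dim B-\dim(BL^m\mid Z_{m+1})\ge\dim Z_1-\sum_{j=1}^m\dim(Z_jL\mid Z_{j+1}).
\]
\end{lem}

\begin{proof}
For $m=0$ take $B=Z_1$. Let $m\ge1$. By induction there is $X\subseteq Z_2$ with
\begin{equation}\label{eq:ch1}
\dim X-\dim(XL^{m-1}\mid Z_{m+1})\ge\dim Z_2-\sum_{j=2}^m\dim(Z_jL\mid Z_{j+1}).
\end{equation}
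Choose $B\subseteq Z_1$ maximizing $\dim B-\dim(BL\mid X)$. Comparison with $Z_1$ gives
\begin{equation}\label{eq:ch2}
\dim B-\dim(BL\mid X)\ge\dim Z_1-\dim(Z_1L\mid Z_2)-\dim Z_2+\dim X,
\end{equation}
and comparison with any $B'\subseteq B$ gives $\dim(BL\mid X+B'L)\le\dim B-\dim B'$.

We claim that for all subspaces $C$ and $T$,
\begin{equation}\label{eq:ch3}
\dim(BCL\mid XC+TL)\le\dim(BC\mid T).
\end{equation}
Let $g_1,\dots,g_r$ be a basis of $C$, and set
\[
T_i=T+g_1B+\dots+g_iB,\qquad T_i'=XC+T_iL,\qquad B_i=\{b\in B:g_ib\in T_{i-1}\}.
\]
Then $T'_i=T'_{i-1}+g_iBL$ and $T'_{i-1}\supseteq g_i(X+B_iL)$. Hence
\[
\dim T_i'-\dim T_{i-1}'\le\dim(BL\mid X+B_iL)\le\dim B-\dim B_i=\dim T_i-\dim T_{i-1}.
\]
Summation over $i$ proves \eqref{eq:ch3}.

Applying \eqref{eq:ch3} with $C=L^j$ and $T=XL^{j-1}$ for $j=1,\dots,m-1$, we get $\dim(BL^m\mid XL^{m-1})\le\dim(BL\mid X)$. Therefore
\[
\dim(BL^m\mid Z_{m+1})\le\dim(BL\mid X)+\dim(XL^{m-1}\mid Z_{m+1}),
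\]
and the lemma follows by adding \eqref{eq:ch1} and \eqref{eq:ch2}.
\end{proof}

We now introduce the generic sections. Let $p$ be a prime, let $P\subset\Z^3$ be a finite set containing $\{-1,0,1\}^3$, and put $K=\conv P$. Let $\K$ be the field of rational functions over $\Fp$ in indeterminates $z_{i,a}$, where $i\in\{1,2,3\}$ and $a\in P$. Set
\[
\Lambda_0=\K[x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}],\qquad
\ell_i=\sum_{a\in P}z_{i,a}x^a,\qquad
\Lambda_i=\Lambda_0/(\ell_1,\dots,\ell_i).
\]
Subspaces and dimensions are taken over $\K$. For $0\le i\le3$, let $L_i\subseteq\Lambda_i$ be the span of the images of the monomials $x^a$ with $a\in P$. For $n\ge0$, let $F_i(n)\subseteq\Lambda_i$ be the span of the images of those with $a\in nK\cap\Z^3$, and let $F_i(n)=0$ for $n<0$. Note that $L_i$ contains the images of $1,\ell_1,\ell_2,\ell_3$, and that $\Lambda_i$ is the increasing union of the spaces $F_i(n)$.

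We use two known results. Hochster's theorem \cite{Ho} states that a normal affine semigroup ring over any field is Cohen--Macaulay. The linear Kneser theorem of Hou, Leung and Xiang \cite{HLX} states that nonzero subspaces $X,Y$ of a finite separable field extension satisfy $\dim XY\ge\dim X+\dim Y-\dim H$, where $H$ is the intermediate field $\{h:hXY\subseteq XY\}$.

\begin{lem}\label{lem:sections}
Let $i\in\{1,2,3\}$.
\begin{enumerate}
\item[(a)] The ring $\Lambda_i$ is a domain. If $f\in\Lambda_{i-1}$ and $\ell_if\in F_{i-1}(n)$, then $f\in F_{i-1}(n-1)$. Moreover,
\begin{equation}\label{eq:diff}
\dim F_i(n)=\dim F_{i-1}(n)-\dim F_{i-1}(n-1).
\end{equation}
\item[(b)] The ring $\Lambda_3$ is a field of degree $6\vol(K)$ over $\K$, and all nonzero subspaces $X,Y\subseteq\Lambda_3$ satisfy
\[
\dim XY\ge\min\{6\vol(K),\ \dim X+\dim Y-1\}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) The graded ring $S=\bigoplus_{n\ge0}F_0(n)t^n$ has dimension four and is Cohen--Macaulay by Hochster's theorem. The toric variety $\operatorname{Proj}S$ is a union of torus orbits indexed by the faces of $K$. Since $o$ is interior to $K$, the element $t$ vanishes exactly on the orbits of the proper faces. Such an orbit has dimension at most two, and $x^at$ has no zero on it if $a$ is a vertex of the face. The vertices belong to $P$, so at each point of the orbit the vanishing of $\ell_1t,\ell_2t,\ell_3t$ imposes three independent linear conditions on their coefficients. As the coefficients are indeterminates, there is no common zero on the orbit. Hence $\ell_1t,\ell_2t,\ell_3t,t$ is a homogeneous system of parameters, and so a regular sequence in every order.

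If $f\in F_0(n)$ lies in the ideal $(\ell_1,\dots,\ell_i)$ of $\Lambda_0$, then $t^m\cdot ft^n$ lies in the ideal $(\ell_1t,\dots,\ell_it)$ of $S$ for large $m$, and hence so does $ft^n$. Thus
\begin{equation}\label{eq:kernel}
F_0(n)\cap(\ell_1,\dots,\ell_i)=\ell_1F_0(n-1)+\dots+\ell_iF_0(n-1).
\end{equation}
In particular $\Lambda_i\ne0$. Eliminating $z_{1,o},\dots,z_{i,o}$, we see that $\Lambda_i$ is a localization of the polynomial ring in the remaining $z_{j,a}$ over $\Fp[x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}]$. So $\Lambda_i$ is a domain, and $\ell_i\ne0$ in $\Lambda_{i-1}$. The other assertions follow from \eqref{eq:kernel} by cancelling $\ell_i$.

(b) For $n\ge0$, $\dim F_0(n)$ is the Ehrhart polynomial of $K$, a cubic with leading coefficient $\vol(K)$. By \eqref{eq:diff}, the domain $\Lambda_3$ has dimension $6\vol(K)$, and so it is a field. The determinant $\det(\partial\ell_i/\partial x_j)$ is a nonzero Laurent polynomial which does not involve the $z_{i,o}$. It is therefore nonzero in $\Lambda_3$, and $\Lambda_3$ is separable over $\K$.

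Thus $\Lambda_3\otimes_\K\Lambda_3=\Lambda_3\times E$, where the first factor is the diagonal. Here $\operatorname{Spec}E$ is the generic fiber, over the space of coefficients $z$, of the scheme
\[
\{(x,y,z):\ x\ne y,\ \ \ell_i(x)=\ell_i(y)=0\text{ for }i=1,2,3\}.
\]
Since $o,e_1,e_2,e_3\in P$, this scheme is a vector bundle over the scheme of pairs of distinct points of the torus. Hence it is integral, and $E$ is a field. If $H$ is an intermediate field, then $\Lambda_3\otimes_H\Lambda_3$ is a quotient of $\Lambda_3\times E$ which retains the first factor. So it is $\Lambda_3$ or $\Lambda_3\times E$, that is, $H=\Lambda_3$ or $H=\K$. Now apply the linear Kneser theorem.
\end{proof}

For a subspace $X\subseteq\Lambda_{i-1}$ and $m\in\N$, let
\[
X:\ell_i^m=\{f\in\Lambda_{i-1}:\ell_i^mf\in X\},
\]
and let $X\slc m$ be the image of this space in $\Lambda_i$. The kernel of the map onto $X\slc m$ is $\ell_i(X:\ell_i^{m+1})$. By Lemma~\ref{lem:sections}, if $X\subseteq F_{i-1}(n)$, then $X:\ell_i^m\subseteq F_{i-1}(n-m)$. Hence
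\begin{equation}\label{eq:slices}
\dim(X:\ell_i^m)=\sum_{h\ge m}\dim X\slc h .
\end{equation}
It is also clear that $X\slc m\,Y\slc{m'}\subseteq(XY)\slc{m+m'}$.

The derivation $\partial/\partial z_{j,a}$ acts on the coefficients of Laurent polynomials and annihilates $\ell_i$ for $i<j$. Hence it acts on $\Lambda_0,\dots,\Lambda_{j-1}$. If $i<j$ and it preserves $X\subseteq\Lambda_{i-1}$, then it preserves every $X\slc m$. The next lemma is a standard differentiation argument; compare \cite{EKL}, or the Borel-fixedness of generic initial ideals \cite[Section 15.9]{Ei}.

\begin{lem}\label{lem:derivation}
If $X\subseteq\Lambda_{i-1}$ is preserved by $\partial/\partial z_{i,a}$ for all $a\in P$, then $L_i\,X\slc m\subseteq X\slc{m-1}$ for $1\le m<p$. In particular, this holds if $X$ is spanned by monomials.
\end{lem}

\begin{proof}
If $\ell_i^mf\in X$, then $X$ contains its derivative $\ell_i^{m-1}(mx^af+\ell_i\,\partial f/\partial z_{i,a})$, and $m\neq0$ in $\K$.
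\end{proof}

Our last tool is a lower bound for the square of a subspace of $F_2(1)$. It rests on an elementary estimate. For $y,y'\in[0,\infty)^3$ write $y'\preceq y$ if $y_1'+\dots+y_j'\le y_1+\dots+y_j$ for $j=1,2,3$. Let $\Delta=\conv\{o,e_1,e_2,e_3\}$, and define
\[
\psi(u)=6u+\tfrac23u^2(1-u^{1/3})^3\qquad(0\le u\le1).
\]
This function is increasing and Lipschitz, and $\psi(u)>6u$ unless $u\in\{0,1\}$.

\begin{lem}\label{lem:simplex}
Let $U\subseteq\Delta$ be a compact set such that $y\in U$ and $y'\preceq y$ imply $y'\in U$. Put $u=6\vol(U)$. Then
\[
48\vol\left(\{y\in U:y_1<\tfrac12,\ y_2<\tfrac12\}\right)\ge\psi(u).
\]
\end{lem}

\begin{proof}
Let $y$ be uniformly distributed in $\Delta$, and write $1-y_1-\dots-y_j=\alpha_1\cdots\alpha_j$. Then $\alpha_1,\alpha_2,\alpha_3$ are independent, with densities $3\alpha^2$, $2\alpha$ and $1$ on $[0,1]$. The indicator of $U$ is non-decreasing in each of them. Let $E$ be the event $\max\{y_1,y_2\}\ge\frac12$. Since $y_2=\alpha_1(1-\alpha_2)$, its indicator is non-increasing in $\alpha_2$, and it does not depend on $\alpha_3$. By Chebyshev's integral inequality,
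\[
\Pr(U\cap E\mid\alpha_1=\alpha)\le f(\alpha)g(\alpha),
\]
where $f$ and $g$ are the conditional probabilities of $U$ and $E$. Here $f$ is non-decreasing, while $g(\alpha)=1$ for $\alpha\le\frac12$ and $g(\alpha)=(1-\frac1{2\alpha})^2$ otherwise. A computation gives, for $0\le s\le1$,
\[
\int_s^1\left(\tfrac14-g(\alpha)\right)3\alpha^2\,d\alpha=\tfrac34\,s\min\{s,1-s\}^2\ge\tfrac34s^3(1-s)^2 .
\]
For $0<\tau<1$ the set $\{f>\tau\}$ is an interval with endpoints $s_\tau$ and $1$, where $s_\tau=1$ if it is empty. If $y\in U$, then $y_1\Delta\subseteq U$, so $y_1\le u^{1/3}$. Thus $s_\tau\ge1-u^{1/3}$. Also $u=\int_0^1(1-s_\tau^3)\,d\tau\le3\int_0^1(1-s_\tau)\,d\tau$. By the Cauchy--Schwarz inequality,
\[
\frac u4-\Pr(U\cap E)\ge\frac34\int_0^1s_\tau^3(1-s_\tau)^2\,d\tau\ge\frac{u^2(1-u^{1/3})^3}{12}.
\]
Hence $8\Pr(U\setminus E)\ge\psi(u)$, which is the assertion.
\end{proof}

The following lemma is similar in spirit to the Castelnuovo inequalities for irregular varieties in \cite{BPS}. We prove it by specializing the $\ell_i$ to $p$-th powers and counting orders of vanishing along a flag, as in the construction of Okounkov bodies \cite{Ok}. This is the step that requires positive characteristic.

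\begin{lem}\label{lem:square}
Let $Q\subset\Z^3$ be a finite set containing $\{-1,0,1\}^3$. Assume that $pQ\subseteq P\subseteq p\conv Q$, where $pQ=\{pv:v\in Q\}$, and put $V=\vol(K)$. If $0\le b\le 1$ and $B\subseteq F_2(1)$ is a subspace with $\dim B\ge bV$, then
\[
\dim B^2\ge\psi(b)V-O(p^2),
\]
where the implied constant depends only on $Q$.
\end{lem}

\begin{proof}
Write $F=F_0(1)$. Lift $B$ to a subspace of $F$ of the same dimension, again called $B$, and put $T=B^2+\ell_1F+\ell_2F\subseteq F_0(2)$. By \eqref{eq:kernel} it suffices to prove
\begin{equation}\label{eq:T}
\dim T\ge2\dim F+\psi(b)V-O(p^2).
\end{equation}

We specialize the variables $z_{i,a}$ with $a\notin pQ$ to zero, one at a time. At each step, the rational functions regular at $z_{i,a}=0$ form a discrete valuation ring. So $B$ has a basis with coefficients in this ring which remains linearly independent at $z_{i,a}=0$. The specialization thus preserves $\dim B$. It cannot increase $\dim T$, which is the rank of a matrix with entries in the same ring.

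Next we extend the field by writing $z_{i,pv}=\zeta_{i,v}^p$ for $v\in Q$. This changes no dimension. Now
\[
\ell_i=\lambda_i^p,\qquad\text{where }\lambda_i=\sum_{v\in Q}\zeta_{i,v}x^v .
\]
Since $B$ has a basis whose coefficients are rational functions of the $\zeta_{i,v}^p$, it is preserved by all the derivations $\partial/\partial\zeta_{i,v}$.

For the rest of the proof we use the generic sections belonging to $Q$ and $\lambda_1,\lambda_2,\lambda_3$, and mark the corresponding objects with a prime. Thus $F=F_0'(p)$, and $\Lambda_3'$ is a field of degree $D=6\vol(\conv Q)=6V/p^3$. The increasing chain of powers of $L_3'$ stabilizes within $D$ steps, at a subfield containing $x_1,x_2,x_3$. Hence $(L_3')^D=\Lambda_3'$. For $X\subseteq\Lambda_0'$ and $s\in\N^3$ put
\[
X_s=X\slc{s_1}\slc{s_2}\slc{s_3}\subseteq\Lambda_3',\qquad \|s\|=s_1+s_2+s_3 .
\]
Then $\dim X=\sum_s\dim X_s$, and $F_s=0$ if $\|s\|>p$. The set $\Sigma=\{s:\|s\|<p,\ B_s\ne0\}$ therefore satisfies
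\begin{equation}\label{eq:Sigma}
\dim B\le D\card\Sigma+O(p^2).
\end{equation}

We apply Lemma~\ref{lem:derivation} at each of the three steps, using $\lambda_2\in L_1'$ and $\lambda_3\in L_2'$. For $\|s\|<p$ this gives
\[
B_s\subseteq B_{s-e_1+e_2},\qquad B_s\subseteq B_{s-e_2+e_3},\qquad L_3'B_s\subseteq B_{s-e_3},
\]
whenever the new index lies in $\N^3$. Each of these moves lowers exactly one of the three partial sums of $s$ by one. Performing them in this order, we see that $s\in\Sigma$, $s'\in\N^3$ and $s'\preceq s$ imply $s'\in\Sigma$. Moreover, $B_{s-De_3}=\Lambda_3'$ if $s\in\Sigma$ and $s_3\ge D$.

We now count contributions to $\dim T=\sum_t\dim T_t$. For $\|s\|\le p$, both $T_{s+pe_1}$ and $T_{s+pe_2}$ contain $F_s$, and these two families of indices share only $(p,p,0)$. So the indices $t$ with $\max\{t_1,t_2\}\ge p$ contribute at least $2\dim F-D$.

Let $\Sigma^*=\{s\in\Sigma:s_1,s_2<p/2\}$. If $s\in\Sigma^*$ has $s_1,s_2\ge1$ and $s_3>D$, then for each $\eta\in\{0,1\}^3$,
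\[
T_{2s-\eta-De_3}\supseteq B_s\,B_{s-\eta-De_3}=\Lambda_3'.
\]
Different pairs $(s,\eta)$ give different indices, and their first two coordinates are less than $p$. Hence
\begin{equation}\label{eq:count}
\dim T\ge2\dim F+8D\card\Sigma^*-O(p^2).
\end{equation}

Finally, let $U=\{y\in[0,\infty)^3:py\preceq s\text{ for some }s\in\Sigma\}$. This set satisfies the hypothesis of Lemma~\ref{lem:simplex}, and $pU\cap\Z^3=\Sigma$. If a subset of $[0,p]^3$ is closed under decreasing the coordinates, then its volume and its number of lattice points differ by $O(p^2)$. So \eqref{eq:Sigma} gives $u=6\vol(U)\ge b-O(1/p)$, and Lemma~\ref{lem:simplex} gives $8D\card\Sigma^*\ge\psi(u)V-O(p^2)$. With \eqref{eq:count}, this proves \eqref{eq:T}.
\end{proof}

\section{Conjecture~\ref{conj} in dimension three: the proof of Theorem~\ref{thm:main}}\label{sec:proof}

Fix $k\ge2$ and a nonempty compact set $A\subset\R^3$. We may assume that $o\in A$. We may also assume that $\vol(\conv A)>0$, since otherwise all volumes vanish. Put
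\[
v_j=\frac{\vol(A[j])}{\vol(\conv A)}.
\]

We first express $v_k$ and $v_{k+1}$ as normalized dimensions. For a positive integer $N$, let $A_N$ be the union of the closed unit lattice cubes meeting $NA$. Then $A[j]\subseteq\frac1NA_N[j]$, and the latter set lies within distance $j\sqrt3/N$ of the compact set $A[j]$. Hence $\vol(A_N[j])/\vol(\conv A_N)\to v_j$.

For a prime $p$, apply the constructions of Section~\ref{sec:tools} with
\[
Q=A_N\cap\Z^3,\qquad P=(pA_N)\cap\Z^3,\qquad V=p^3\vol(\conv A_N).
\]
As $A_N$ is a finite union of lattice cubes, $P[j]=(pA_N[j])\cap\Z^3$. For fixed $N$, $j$ and $n$ we thus have
\[
\dim L_0^j=p^3\vol(A_N[j])+O(p^2),\qquad \dim F_0(n)=n^3V+O(p^2).
\]
Choose $p=p_N>k$ so large that these error terms for $j,n\le k+1$, and the one in Lemma~\ref{lem:square}, are $o(V)$ as $N\to\infty$.

From now on, a subspace means a sequence of subspaces indexed by $N$, and all constructions and inclusions are understood for each $N$. To avoid passing to subsequences we fix a nonprincipal ultrafilter, and write
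\[
|X|=\lim\frac{\dim X}{V}
\]
for the limit along it. Then $|L_0^k|=v_k$ and $|L_0^{k+1}|=v_{k+1}$. By \eqref{eq:diff},
\[
|F_i(0)|=0,\qquad|F_2(1)|=|F_3(1)|=1,\qquad|F_2(2)|=6,\qquad|F_3(2)|=5 .
\]
Lemmas~\ref{lem:sections} and~\ref{lem:square} give
\begin{align}
|XY|&\ge\min\{6,|X|+|Y|\}&&\text{for nonzero }X,Y\subseteq\Lambda_3,\label{eq:kneser}\\
|B^2|&\ge\psi(|B|)&&\text{for }B\subseteq F_2(1).\label{eq:square}
\end{align}

Define subspaces of $\Lambda_2$ by
\[
R_n=L_1^k\slc{k-n}\quad(1\le n\le k),\qquad R_{k+1}=L_2^{k+1},
\]
and put $r_n=|R_n|$. Then $R_k=L_2^k$ and $R_n\subseteq F_2(n)$. By Lemma~\ref{lem:derivation},
\begin{equation}\label{eq:module}
L_2R_n\subseteq R_{n+1}\qquad(1\le n\le k).
\end{equation}
The next lemma reduces the problem to the numbers $r_n$.

\begin{lem}\label{lem:reduction}
We have
\[
v_k\le\sum_{n=1}^k(k+1-n)r_n\qquad\text{and}\qquad v_{k+1}-v_k\ge\sum_{n=1}^{k+1}r_n .
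\]
\end{lem}

\begin{proof}
For $0\le m\le k$, repeated use of Lemma~\ref{lem:derivation} gives $\ell_2^m\cdot L_0^k\slc m\subseteq L_0^k\slc0=L_1^k$. By \eqref{eq:slices},
\[
|L_0^k\slc m|\le|L_1^k:\ell_2^m|=r_1+\dots+r_{k-m}.
\]
Summation over $m$ gives the first inequality.

The kernel of the surjection $L_0^{k+1}\to L_1^{k+1}$ contains $\ell_1L_0^k$, and that of $L_1^{k+1}\to L_2^{k+1}$ contains $\ell_2L_1^k$. Hence $v_{k+1}\ge v_k+|L_1^k|+r_{k+1}$. As $|L_1^k|=r_1+\dots+r_k$, this is the second inequality.
\end{proof}

For convex $A$ one has $r_1=1$ and $r_n=6(n-1)$ for $n\ge2$. The following main estimate is an equality in that case.

\begin{lem}\label{lem:main}
Let $c=\max\{(n-1)r_n-(n-2)r_{n+1}:2\le n\le k\}$. Then
\[
r_{k+1}\ge\max\{c,\psi(r_1)\}+(k-1)c .
\]
\end{lem}

\begin{proof}
For $0\le j\le m\le k+1$ with $m\ge1$, put $R_{m,j}=R_m:\ell_3^{m-j}\subseteq F_2(j)$. By \eqref{eq:module}, for $m\le k$,
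\begin{equation}\label{eq:inclusions}
R_{m,j}\subseteq R_{m+1,j}\qquad\text{and}\qquad L_2R_{m,j}\subseteq R_{m+1,j+1}.
\end{equation}
Fix an index $n$ at which the maximum defining $c$ is attained. Put $\tau=r_{n+1}-r_n$, so that $c=r_n-(n-2)\tau$.

\emph{Step 1: a chain of subspaces.}
Let $Z_j=R_{n,j}$ for $1\le j\le n$, and $Z_j=R_j$ for $n\le j\le k+1$. Since $1\in L_2$, the image of $R_{n,j}$ in $\Lambda_3$ lies in that of $R_{n+1,j+1}$. By \eqref{eq:slices}, the difference $|R_{n+1,j+1}|-|R_{n,j}|$ is therefore non-decreasing in $j$. So it is at most $\tau$, its value at $j=n$. For $j<n$, both $Z_jL_2$ and $Z_{j+1}$ lie in $R_{n+1,j+1}$, whence
\begin{equation}\label{eq:loss}
0\le|Z_jL_2+Z_{j+1}|-|Z_{j+1}|\le\tau+|Z_j|-|Z_{j+1}|\qquad(1\le j<n).
\end{equation}
For $n\le j\le k$ we have $Z_jL_2\subseteq Z_{j+1}$. We claim that
\begin{equation}\label{eq:line}
|Z_j|\ge c+(j-2)\tau\qquad(2\le j\le k+1).
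\end{equation}
There is equality for $j=n$ and $j=n+1$. For smaller $j$ the claim follows from \eqref{eq:loss}. For larger $j$ it follows from the definition of $c$, which shows that $(r_j-c)/(j-2)$ is non-decreasing for $3\le j\le k+1$.

\emph{Step 2: an approximate multiplier.}
Apply Lemma~\ref{lem:chain} to $L_2$ and $Z_1,\dots,Z_{k+1}$. By \eqref{eq:loss}, the normalized right-hand side in that lemma is at least $r_n-(n-1)\tau=c-\tau$. We may also replace $Z_1$ by $F_2(1)$. Since $F_2(1)L_2+Z_2\subseteq F_2(2)$, the right-hand side is then at least
\[
1-(6-|Z_2|)-\big((n-2)\tau+|Z_2|-r_n\big)=c-5 .
\]
Put $\beta=\max\{c-\tau,c-5\}$. We obtain a subspace $B\subseteq F_2(1)$ such that
\begin{equation}\label{eq:B}
|B|\ge\beta+\varepsilon,\qquad\text{where}\quad Y=R_{k+1}+BR_k,\quad\varepsilon=|Y|-r_{k+1}\ge0 .
\end{equation}
We may assume that $1\in B$, as adjoining $1$ does not change $Y$. For $k=2$ the space $B$ is not needed, and we take $Y=R_3$ and $\varepsilon=0$ instead.

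\emph{Step 3: a lower bound for $|Y|$.}
For $1\le j\le k$ let $W_j=R_k\slc{k-j}\subseteq F_3(j)$ and $w_j=|W_j|$. Each $W_j$ contains $1$, and $W_k=L_3^k$. By Lemma~\ref{lem:derivation}, $L_3W_j\subseteq W_{j+1}$ for $j<k$. Thus
\[
w_1\le\dots\le w_k,\qquad w_1\le1,\qquad w_2\le5 .
\]
By \eqref{eq:inclusions} we have $Z_j\subseteq R_{k,j}$ for $j\le k$. So \eqref{eq:slices} and \eqref{eq:line} give
\begin{equation}\label{eq:partial}
w_1+\dots+w_j\ge c+(j-2)\tau\qquad(2\le j\le k).
\end{equation}
We estimate the terms of the identity
\[
|Y|=|Y:\ell_3^{k-1}|+\sum_{j=2}^k|Y\slc{k-j}|.
\]
The space $Y:\ell_3^{k-1}$ contains $R_{k+1,2}\supseteq Z_2$. It also contains $R_1^2$, because two applications of \eqref{eq:module} give
\[
\ell_3^{k-1}R_1^2\subseteq R_1R_k=R_1L_2^k\subseteq R_{k+1}.
\]
By \eqref{eq:line} and \eqref{eq:square}, the first term is at least $\max\{c,\psi(r_1)\}$.

For the other terms, put
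\[
q_j=\min\{6,w_j+\beta\}\quad(2\le j<k),\qquad q_k=\min\{6,w_k+w_1\}.
\]
We have $W_1W_k=W_1L_3^k\subseteq L_3W_k=L_3^{k+1}\subseteq Y\slc0$, so $|Y\slc0|\ge q_k$ by \eqref{eq:kneser}. For $2\le j<k$ we have $Y\slc{k-j}\supseteq B\slc0\,W_j$. Here $|B\slc0|=|B|$, since $B:\ell_3\subseteq F_2(0)$. By \eqref{eq:kneser} and \eqref{eq:B},
\[
|Y\slc{k-j}|\ge\min\{6,w_j+|B|\}\ge q_j .
\]
If $k\ge3$, the term with $j=2$ is even at least $q_2+\varepsilon$, because $w_2+|B|\le6$. Since $|Y|=r_{k+1}+\varepsilon$, we conclude in all cases that
\[
r_{k+1}\ge\max\{c,\psi(r_1)\}+q_2+\dots+q_k .
\]

\emph{Step 4: the inequality $q_2+\dots+q_k\ge(k-1)c$.}
By \eqref{eq:partial}, $c\le w_1+w_2\le6$, and so $q_k\ge c$. If all $q_j$ are less than $6$, then \eqref{eq:partial} and $\tau+\beta\ge c$ give
\[
q_2+\dots+q_k=w_1+\dots+w_k+(k-2)\beta\ge c+(k-2)(\tau+\beta)\ge(k-1)c .
\]
Otherwise let $m$ be the least index with $q_m=6$. Then $q_j=6$ for $m\le j<k$, so $q_j\ge c$ for all $j\ge m$. This finishes the proof if $m=2$. If $m\ge3$, we also use $w_1\le1$ and $\beta+5\ge c$ to get
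\begin{align*}
q_2+\dots+q_m&=(w_1+\dots+w_{m-1})+(m-2)\beta+6-w_1\\
&\ge c+(m-3)(\tau+\beta)+\beta+5\ge(m-1)c .
\end{align*}
Adding $q_{m+1},\dots,q_k$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\rho=(1+\frac1k)^3$, and $\gamma_n=1-(\rho-1)(k+1-n)$ for $1\le n\le k+1$. We have to show that $v_{k+1}\ge\rho v_k$. By Lemma~\ref{lem:reduction},
\begin{equation}\label{eq:start}
v_{k+1}-\rho v_k\ge\sum_{n=1}^{k+1}\gamma_nr_n+(\rho-1)\left(\sum_{n=1}^k(k+1-n)r_n-v_k\right),
\end{equation}
and the last term is non-negative. Let
\[
\sigma=\frac{(k+1)(2k+1)}{6k^2},\qquad\mu=\frac{(k+1)(3k+2)}{6k^2}.
\]
Then $0<\sigma<\mu$, and $\mu<1$ if $k\ge3$. Direct computation gives $\gamma_1=-6\sigma$ and
\begin{equation}\label{eq:sums}
\begin{split}
\sum_{n=2}^{k+1}(n-1)\gamma_n&=\binom{k+1}2-(\rho-1)\binom{k+1}3=\sigma,\\
\sum_{n=2}^{k+1}(n-2)\gamma_n&=\binom k2-(\rho-1)\binom k3=(k-1)\mu .
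\end{split}
\end{equation}

With $c$ as in Lemma~\ref{lem:main}, put $\theta=r_{k+1}-kc$. That lemma states that
\begin{equation}\label{eq:theta}
\theta\ge0\qquad\text{and}\qquad\theta+c\ge\psi(r_1)\ge6r_1 .
\end{equation}
For $2\le n\le k+1$ define
\[
h_n=(n-1)c+\frac{n-2}{k-1}\,\theta-r_n .
\]
Then $h_{k+1}=0$, and the definition of $c$ gives $(n-1)h_n\ge(n-2)h_{n+1}$ for $2\le n\le k$. So $h_2\ge0$, and $h_n/(n-2)$ is non-increasing for $3\le n\le k+1$. By \eqref{eq:sums},
\begin{equation}\label{eq:three}
\sum_{n=1}^{k+1}\gamma_nr_n=\sigma(\theta+c-6r_1)+(\mu-\sigma)\theta-\sum_{n=2}^k\gamma_nh_n .
\end{equation}
The first two terms on the right are non-negative by \eqref{eq:theta}.

We claim that $\sum_{n=2}^k\gamma_nh_n\le0$, with equality only if all $h_n$ vanish. Since $\rho-1>3/k$, we have $\gamma_2<0$, which takes care of the term $n=2$. For $k\ge3$ consider the partial sums $\Gamma_m=\sum_{n=3}^m(n-2)\gamma_n$, where $3\le m\le k$. By \eqref{eq:sums} and $\gamma_{k+1}=1$, we have $\Gamma_k=(k-1)(\mu-1)<0$. As $\gamma_n$ increases with $n$, the negative summands come first, so all $\Gamma_m$ are negative. Summation by parts gives
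\[
\sum_{n=3}^k\gamma_nh_n=\sum_{m=3}^k\Gamma_m\left(\frac{h_m}{m-2}-\frac{h_{m+1}}{m-1}\right),
\]
and the claim follows. By \eqref{eq:start} and \eqref{eq:three}, $v_{k+1}\ge\rho v_k$.

Now suppose that $v_{k+1}=\rho v_k$. Then all the non-negative terms above vanish. Thus $\theta=0$, $c=\psi(r_1)=6r_1$, and $r_n=6(n-1)r_1$ for $n\ge2$. Moreover,
\[
v_k=\sum_{n=1}^k(k+1-n)r_n=k^3r_1 .
\]
The equation $\psi(r_1)=6r_1$ forces $r_1\in\{0,1\}$. If $r_1=0$, then $v_{k+1}=\rho v_k=0$. If $r_1=1$, then $\frac1kA[k]$ is a closed subset of full measure in the convex body $\conv A$, and so the two sets coincide.

Conversely, if $\vol(A[k+1])=0$ or $\frac1kA[k]=\conv A$, then the reverse of \eqref{eq:BMW} is obvious, and equality holds.
\end{proof}

\section{Additional remarks and questions}\label{sec:remarks}

\begin{rem}
The strict inequality in Theorem~\ref{thm:main} is uniform in $A$. For a compact set $A\subset\R^3$ with $\vol(\conv A)>0$, let $\delta_k(A)=\vol(\frac1kA[k])/\vol(\conv A)$. For all $k\ge2$ and $\eta>0$ there is $\kappa>0$ such that
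\[
\eta\le\delta_k(A)\le1-\eta\quad\text{implies}\quad\delta_{k+1}(A)\ge\delta_k(A)+\kappa .
\]
Otherwise there is a sequence of sets with $\delta_k\in[\eta,1-\eta]$ and $\delta_{k+1}-\delta_k\to0$. Discretize each of them with $N$, and then $p$, so large that all normalized errors tend to zero, and take the limits in Section~\ref{sec:proof} along this sequence. The proof applies without change and yields $\lim\delta_k\in\{0,1\}$, a contradiction.
\end{rem}

\begin{rem}
The key lemma of \cite{FLZ} compares $M$ with $M+B$ for every compact set $M$ between $B[k]$ and $k\conv B$, where $B$ is the union of the edges of a simplex at one vertex. No such statement holds for general compact sets $B$. If $B$ is the vertex set of a tetrahedron and $M=B[k-1]+\conv B$, then $B[k]\subseteq M\subseteq k\conv B$, but
\[
\frac{\vol(M+B)}{\vol(M)}=\binom{k+3}3\Big/\binom{k+2}3=1+\frac3k<\left(1+\frac1k\right)^3 .
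\]
So a proof of Theorem~\ref{thm:main} must use that $A[k]$ is exactly a $k$-fold sum. In ours this is the identity $R_k=L_2^k$, used in Steps 2 and 3 of the proof of Lemma~\ref{lem:main}.
\end{rem}

\begin{rem}
By Theorem~\ref{thm:main} and \cite{FMMZ1}, the least dimension in which Conjecture~\ref{conj} fails lies between $4$ and $12$. Our argument does not decide the case $d=4$. The positivity of $\sigma$ in \eqref{eq:sums} is the case $d=3$ of the inequality
\[
\frac{k+d-1}{k-1}>\left(1+\frac1k\right)^d ,
\]
and for $d=4$ this inequality is reversed for every $k\ge2$. Does Conjecture~\ref{conj} hold in $\R^4$, at least for $k=2$?
\end{rem}

\begin{thebibliography}{99}

\bibitem{ACGH} E. Arbarello, M. Cornalba, P. A. Griffiths and J. Harris, \emph{Geometry of Algebraic Curves, Vol. I}, Springer, 1985.

\bibitem{ABBN} S. Artstein, K. Ball, F. Barthe and A. Naor, \emph{Solution of Shannon's problem on the monotonicity of entropy}, J. Amer. Math. Soc. \textbf{17} (2004), 975--982.

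\bibitem{BPS} M. \'A. Barja, R. Pardini and L. Stoppino, \emph{Linear systems on irregular varieties}, J. Inst. Math. Jussieu \textbf{19} (2020); arXiv:1606.03290.

\bibitem{BMW} S. Bobkov, M. Madiman and L. Wang, \emph{Fractional generalizations of Young and Brunn--Minkowski inequalities}, Contemp. Math. \textbf{545} (2011), 35--53.

\bibitem{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995), 193--219.

\bibitem{Ei} D. Eisenbud, \emph{Commutative Algebra with a View Toward Algebraic Geometry}, Springer, 1995.

\bibitem{EM} S. Eliahou and E. Mazumdar, \emph{Iterated sumsets and Hilbert functions}, J. Algebra \textbf{593} (2022), 274--294.

\bibitem{El} J. Elias, \emph{Sumsets and projective curves}, Mediterr. J. Math. \textbf{19} (2022); arXiv:2202.00590.

\bibitem{EG} W. R. Emerson and F. P. Greenleaf, \emph{Asymptotic behavior of products $C^p=C+\dots+C$ in locally compact abelian groups}, Trans. Amer. Math. Soc. \textbf{145} (1969), 171--204.

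\bibitem{FLZ} M. Fradelizi, Z. L\'angi and A. Zvavitch, \emph{Volume of the Minkowski sums of star-shaped sets}, Proc. Amer. Math. Soc. Ser. B \textbf{9} (2022), 358--372.

\bibitem{FMMZ1} M. Fradelizi, M. Madiman, A. Marsiglietti and A. Zvavitch, \emph{Do Minkowski averages get progressively more convex?}, C. R. Math. Acad. Sci. Paris \textbf{354} (2016), 185--189.

\bibitem{FMMZ2} M. Fradelizi, M. Madiman, A. Marsiglietti and A. Zvavitch, \emph{The convexification effect of Minkowski summation}, EMS Surv. Math. Sci. \textbf{5} (2018), 1--64.

\bibitem{FMMSZ} M. Fradelizi, A. Manui, M. Meyer, M. Szusterman and A. Zvavitch, \emph{Convexification effects of $L_p$-sums}, arXiv:2611.32879 (2026).

\bibitem{Ho} M. Hochster, \emph{Rings of invariants of tori, Cohen--Macaulay rings generated by monomials, and polytopes}, Ann. of Math. \textbf{96} (1972), 318--337.

\bibitem{HLX} X.-D. Hou, K. H. Leung and Q. Xiang, \emph{A generalization of an addition theorem of Kneser}, J. Number Theory \textbf{97} (2002), 1--9.

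\bibitem{Kh} A. G. Khovanski\u{\i}, \emph{Newton polyhedron, Hilbert polynomial, and sums of finite sets}, Funct. Anal. Appl. \textbf{26} (1992), 276--281.

\bibitem{Le} C. Lecouvey, \emph{Pl\"unnecke and Kneser type theorems for dimension estimates}, Combinatorica \textbf{34} (2014); arXiv:1109.0134.

\bibitem{Ok} A. Okounkov, \emph{Brunn--Minkowski inequality for multiplicities}, Invent. Math. \textbf{125} (1996), 405--411.

\bibitem{Pe} G. Petridis, \emph{New proofs of Pl\"unnecke-type estimates for product sets in groups}, Combinatorica \textbf{32} (2012), 721--733.

\bibitem{Ru} I. Z. Ruzsa, \emph{Sumsets and structure}, in: Combinatorial Number Theory and Additive Group Theory, Birkh\"auser, 2009.

\bibitem{St} R. M. Starr, \emph{Quasi-equilibria in markets with non-convex preferences}, Econometrica \textbf{37} (1969), 25--38.

\end{thebibliography}

\end{document}
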